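\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\Z{\mathbf Z}
\def\R{\mathbf R}
\def\ee{\mathbf E}
\def\pp{\mathbf P}
\def\F{\mathcal F}
\def\cZ{\mathcal Z}
\def\cE{\mathcal E}
\def\cM{\mathcal M}
\def\lap{\mathcal L}
\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}

\title{The Maximum Fluctuation of Internal DLA\\ for Cylinders and the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Internal diffusion-limited aggregation (internal DLA) builds a random set of lattice sites one particle at a time. In the plane $\Z^2$ we begin with $A(0)=\emptyset$. The $T$th particle performs simple random walk from the origin and settles at the first site $v_T$ that it finds outside $A(T-1)$, so that
\[
A(T)=A(T-1)\cup\{v_T\}.
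\]
On the cylinder $\Z_N\times\Z$ the rule is the same, except that $A(0)$ consists of row $0$ and everything below it, and each walk starts at a uniformly chosen site of row $0$.

The cluster is very nearly a disk in the first case and a half-cylinder in the second. In this paper we find its largest deviation from that shape, up to a random error of order one. For a disk of radius $N$, or a cylinder of circumference $N$, the deviation on each side is
\[
\frac1{\sqrt\pi}\Big(\log N-\frac34\log\log N\Big).
\]
We also prove a central limit theorem for the fluctuation at a single lattice site.

The model is due to Meakin and Deutch \cite{MD} and, independently, to Diaconis and Fulton \cite{DF}. Lawler, Bramson and Griffeath \cite{LBG} identified the limit shape in 1992, and Lawler \cite{La} bounded the fluctuations by roughly the cube root of the radius. Logarithmic upper bounds were obtained in 2010 by Jerison, Levine and Sheffield \cite{JLS1} and by Asselah and Gaudilli\`ere \cite{AG1,AG2}. The version for cylinders was stated in \cite{JLS3}, and proved and extended by Levine and Silvestri \cite{LS}. We will use these results in the following form.

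\begin{theorem}[{\cite[Theorem 1]{JLS1}, \cite[Theorem 1.2]{LS}}]\label{known}
For each $p$ there is a constant $C$ such that the following hold for large $r$ and $N$.

(a) In the plane, with probability at least $1-r^{-p}$, the set $A(\lfloor\pi r^2\rfloor)$ lies between the lattice disks of radii $r\pm C\log r$.

(b) On the cylinder, translate the cluster after each step so that its lowest incomplete row is row $1$. The resulting Markov chain is positive recurrent. Under its stationary law $\mu_N$, the height of the cluster is at most $C\log N$ with probability at least $1-N^{-p}$.
\end{theorem}

Much less was known in the opposite direction. Asselah and Gaudilli\`ere \cite{AG3} found the right order in dimensions three and higher. In the plane they obtained deviations of size $\sqrt{\log r\log\log r}$ for infinitely many $r$, and conjectured $\log r$. Friedrich and Levine \cite{FL} estimated the constant numerically. Levine and Silvestri \cite{LS} conjectured that the height under $\mu_N$, divided by $\log N$, tends to a positive constant. The recent paper of Bou-Rabee, Silvestri and Yadin \cite{BSY} records that even the sharpness of the order $\log r$ is open.

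The reason to expect this order is the Gaussian free field. Jerison, Levine and Sheffield showed that the fluctuations, averaged against fixed smooth test functions, converge to this field on the cylinder \cite{JLS3} and to a variant of it in the plane \cite{JLS2}. Other cylinders are treated in \cite{BSY}. It is observed in \cite{JLS3} that if the gaussian description stayed accurate down to the lattice spacing, then the typical fluctuation would be of order $\sqrt{\log N}$ and the largest of order $\log N$. We prove both predictions, with their constants.

The next section states the results. Section 3 constructs the martingales that we use. In Section 4 we show that the arrival time of a site equals one of these martingales up to an error of order one, and we deduce the central limit theorem. Section 5 treats the maximum, and the last section lists what remains open.

\section{Main results}

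We write sites as complex numbers and treat the two geometries together. Define the height of a site, and the nominal height of the cluster, by
\[
\begin{array}{lll}
h(v)=\Im v,& t(T)=T/N&\mbox{on the cylinder,}\\
h(v)=|v|,& t(T)=\sqrt{T/\pi}&\mbox{in the plane.}
\end{array}
\]
In the plane, $N$ is simply a large parameter. The outer and inner errors are
\[
\delta^+(T)=\max_{v\in A(T)}h(v)-t(T),\qquad
\delta^-(T)=t(T)-\min_{v\notin A(T)}h(v).
\]
For $D=1,2$ put
\[
m_D=\sqrt{\frac D\pi}\Big(\log N-\frac3{4D}\log\log N\Big).
\]

\begin{theorem}[Fixed time]\label{fixed}
Fix $\eta>0$. On the cylinder let $T\ge\eta N^2$ be arbitrary, and in the plane let $N=t(T)$. There are $C,c>0$, depending only on $\eta$, such that for large $N$, either sign, and $0\le y\le\log N$,
\[
\pp(\delta^\pm(T)\ge m_1+y)\le C(1+y)e^{-2\sqrt\pi\,y},\qquad
\pp(\delta^\pm(T)\le m_1-y)\le Ce^{-cy}.
\]
\end{theorem}

The bound stated in \cite{JLS3} is uniform over a macroscopic range of times. That problem has a different constant.

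\begin{theorem}[Range of times]\label{range}
Fix $0<y_0<y_1$. In either geometry let $\delta_*^\pm$ be the maximum of $\delta^\pm(T)$ over $y_0N\le t(T)\le y_1N$. There are $C,c>0$ such that for large $N$ and $0\le y\le\log N$,
\[
\pp(\delta_*^\pm\ge m_2+y)\le C(1+y)e^{-2\sqrt{2\pi}\,y},\qquad
\pp(\delta_*^\pm\le m_2-y)\le Ce^{-cy}.
\]
\end{theorem}

The conjectures of \cite{AG3} and \cite{LS} follow.

\begin{corollary}\label{cor}
(a) In the plane, almost surely, for either sign,
\[
\limsup_{T\to\infty}\frac{\delta^\pm(T)}{\log t(T)}=\sqrt{\frac2\pi}.
\]
(b) Under $\mu_N$, the height of the cluster minus $2m_1$ is tight. In particular, the height divided by $\log N$ tends to $2/\sqrt\pi$ in probability.
\end{corollary}

For (a), apply Theorem \ref{range} with $N=2^i$, $y_0=1$, $y_1=2$, $y=\sqrt{\log N}$, and use the Borel--Cantelli lemma. For (b), the height of the translated cluster is $\delta^++\delta^-+1$. Theorem \ref{fixed} is uniform in $T$, and $\mu_N$ is the Ces\`aro limit of the laws at time $T$.

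Our last result removes the test function from the central limit theorems of \cite{JLS2,JLS3}. Let $\tau_z$ be the time at which $z$ joins the cluster, and define its lateness by
\[
L(z)=t(\tau_z)-h(z).
\]

\begin{theorem}[Single sites]\label{clt}
Fix $0<y_0<y_1$. In either geometry let $z_1,\dots,z_p$ be sites, depending on $N$, with heights in $[y_0N,y_1N]$. Suppose that
\[
1-\frac{\log(1+|z_i-z_j|)}{\log N}\to\Sigma_{ij}.
\]
Then $\sqrt{2\pi/\log N}\,(L(z_1),\dots,L(z_p))$ tends in law to a mean zero gaussian vector with covariance $\Sigma$.
\end{theorem}

Here is a heuristic account of $m_D$. The largest of $N^D$ gaussians of variance $\frac1{2\pi}\log N$ should be near $\sqrt{D/\pi}\log N$. About $N$ sites compete at a fixed time, and about $N^2$ over a range of times. The second term of $m_D$ is the correction that Bramson \cite{Br} found for branching Brownian motion. It also holds for logarithmically correlated gaussian fields \cite{BZ,DRZ} and for some non-gaussian ones \cite{CMN}.

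The main step in the proof is Lemma \ref{flat}, which says that the cluster is flat at every scale around a given site, with constants that do not depend on $N$. It is a local version of the comparison between early and late points in \cite{JLS1}. After that we follow Bramson's barrier method. In place of the usual two-point estimates we bound the quadratic variation of one martingale.

\section{Martingales and the Poisson kernel}

Fix $\eta\in(0,1]$ and a level $t_*\ge\eta N$. In the plane assume also that $t_*\le N/\eta$. Let $\bar R$ be the largest power of two not exceeding $\eta N/100$. Write $B(z,r)$ for the closed Euclidean ball, and put
\begin{align*}
S(r)&=\{v:h(v)\le r\},& W&=\{v:|h(v)-t_*|\le10\bar R\},\\
U&=S(t_*+10\bar R)\setminus A(0),& J&=\{T:|t(T)-t_*|\le5\bar R\}.
\end{align*}
A \emph{target} is a site $z$ with $|h(z)-t_*|\le\bar R$. A \emph{ring} is a set $\{r\le h<r+1\}$. The filtration of the process is $\F_T$.

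We will choose, in this order, a large absolute constant $\lambda\ge1$, a large integer $k$, and a large power of two $R_0$. Then we take $N$ large. The letters $C_0,c_0$ denote absolute constants that \emph{do not depend on these choices}. Constants written $C$, $c$ or $O(\cdot)$ may depend on $\eta,\lambda,k$ and, from Section 4 on, on $R_0$. All may change from line to line, and none depends on $N$ or $t_*$. We often use the fact that for $r,\ell\ge1$,
\begin{equation}\label{count}
\#\{v\in B(w,r): x\le h(v)\le x+\ell\}\le C_0r\ell .
\end{equation}

Let $\Lambda=C_0\log N$, and let $\Omega$ be the event that
\[
S(t(T)-\Lambda)\subset A(T)\subset S(t(T)+\Lambda)\quad\mbox{for all }T\in J.
\]
For a suitable $C_0$ we have $\pp(\Omega^c)\le N^{-100}$. Since $\#J=O(N^2)$, it suffices to consider one $T$ at a time, and in the plane this is Theorem \ref{known}(a).

On the cylinder let $\ell=\lceil C\log N\rceil$, with $C$ from Theorem \ref{known}(b). Use the same walks to grow $A$, a cluster $A'$ started from $\mu_N$, and a cluster $A''$ started from $S(\ell)$. This coupling preserves inclusions. With probability at least $1-2N^{-p}$, both $A'(0)$ and the translate of $A'(T)$ have height at most $\ell$. In that case $A(T)\subset A'(T)\subset A''(T)$, and counting sites gives $S(t(T)-\ell)\subset A'(T)\subset S(t(T)+2\ell)$. As $A''$ has the law of $A$ raised by $\ell$ rows, the claim follows.

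Let $\zeta$ be the smaller of $\max J$ and the first time the cluster leaves $S(t_*+9\bar R)$. Then $v_T\in U$ for $T\le\zeta$, and $\zeta=\max J$ on $\Omega$.

\medskip
Let $\lap f(v)=\sum_{u\sim v}(f(u)-f(v))$. There is a function $g$ with
\begin{equation}\label{green}
\lap g=1_{\{0\}},\qquad |g(v)-G(v)|\le C_0|v|^{-2}\quad(v\ne0),
\end{equation}
where $G(v)=\frac1{2\pi}\log|v|$ in the plane and $G(v)=\frac1{2\pi}\log|2\sin(\pi v/N)|$ on the cylinder. In the plane this is the expansion of the potential kernel \cite[Theorem 4.4.4]{LL}. On the cylinder take
\[
g(x+iy)=\frac{|y|}{2N}-\sum_{j\in\Z_N\setminus\{0\}}\frac{e^{2\pi ijx/N-\varrho_j|y|}}{2N\sinh\varrho_j},
\qquad \cosh\varrho_j=2-\cos\frac{2\pi j}N .
\]
For $|j|\le N/2$ we have $\varrho_j=2\pi|j|/N+O(|j|^3/N^3)$ and $\varrho_j\ge c_0|j|/N$. Termwise comparison with the Fourier series of $G$ gives \eqref{green} for $|y|\ge N$. Next, add to $G$ the sum of the planar error $g-G$ over the translates $v+N\Z$. By Euler's product for the sine, the result has Laplacian $1_{\{0\}}$. It differs from the cylinder's $g$ by $o(1)$ at infinity, so the two are equal. This gives \eqref{green} for $|y|\le N$.

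For $w\in W$ let $w^*$ be the point at distance $2k$ directly above $w$ (in the plane, ``above'' means radially outward). Extend $g$ by bilinear interpolation, and define
\[
\psi_w(v)=\frac{g(v-w^*)-g(v-w)}k
\]
on the cylinder. In the plane use the same formula minus $1/(2\pi|w|)$. This is essentially the approximate Poisson kernel of \cite{JLS1}, with its poles moved apart so that it is uniformly small. Let $\kappa_w$ be the mean of $\psi_w$ at the starting point of a walk, and set
\[
\phi_w=\psi_w-\kappa_w,\qquad M_w(T)=\sum_{i\le T}\phi_w(v_i).
\]
By \eqref{green}, $|\psi_w|\le C_0(\log k)/k$, and we choose $k$ so that $|\psi_w|\le1/(8\lambda)$. The function $\psi_w$ is subharmonic off $w$ and harmonic off $B(w,3k)$. By optional stopping,
\begin{equation}\label{mart}
\ee(\phi_w(v_T)\mid\F_{T-1})\ \begin{cases}\ge0&\mbox{if }w\notin A(T-1),\\=0&\mbox{if }A(T-1)\cap B(w,3k)=\emptyset.\end{cases}
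\end{equation}

\begin{lemma}\label{kernel}
Let $w,w'\in W$.

(a) For $v\in W$, with some $\Theta=\Theta(v,w)\in[c_0,C_0]$,
\[
\psi_w(v)=\frac{\Theta\cdot(h(w)-h(v))+O(1)}{1+|v-w|^2}.
\]

(b) The sum of $|\psi_w|$ over a ring in $W$ is $O(1)$. For $\ell\ge1$ and fixed $\beta$, its sum over $\{v\in W:|h(v)-h(w)|\le\ell+\beta|v-w|^{1/4}\}$ is at most $C_0\ell+C_\beta$.

(c) For $v\in U$,
\[
|\phi_w(v)|\le\frac C{1+|v-w|},\qquad
|\phi_w(v)-\phi_{w'}(v)|\le\frac{C|w-w'|}{(1+|v-w|)(1+|v-w'|)} .
\]

(d) For $1\le R\le\bar R$, the sum of $2\pi\phi_w^2$ over $S(h(w)-R)\setminus A(0)$ is $\log(N/R)+O(1)$.

(e) For $t_*-9\bar R\le r<h(w)$, the sum of $\phi_w$ over $S(r)\setminus A(0)$ is $O(1)$.
\end{lemma}

\begin{proof}
Put $\Pi=N$, $q=e^{2\pi i(w-v)/N}$ on the cylinder, and $\Pi=2\pi|w|$, $q=v/w$ in the plane. By \eqref{green} and Taylor's formula, for $v\in U\setminus\{w\}$,
\[
\psi_w(v)=\frac{1-|q|^2}{\Pi\,|1-q|^2}+O(|v-w|^{-2}).
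\]
We have $\kappa_w=1/\Pi$ on the cylinder and $\kappa_w=1/\Pi+O(N^{-2})$ in the plane. Hence
\begin{equation}\label{phi}
\phi_w(v)=\frac2\Pi\,\Re\frac q{1-q}+O(|v-w|^{-2}).
\end{equation}
Parts (a) and (c) can be read from these two formulas, using $|1-q|\asymp\min(1,|v-w|/N)$ and, on the cylinder, $|q|\le C_0e^{-|v-w|/N}$.

By (a) and \eqref{count}, a ring whose height differs from $h(w)$ by $i$ contributes at most $C_0+C/(1+i)$ to the sums in (b). So the sites with $|h(v)-h(w)|\le2\ell$ contribute at most $C_0\ell+C$. The remaining sites have $|h(v)-h(w)|\le2\beta|v-w|^{1/4}$. Those at distance between $r$ and $2r$ from $w$ contribute at most $C_\beta r^{-1/2}$, and we sum over dyadic $r$.

The mean of $(\Re\frac q{1-q})^2$ over a circle of fixed $|q|<1$ is $\frac12|q|^2/(1-|q|^2)$. So the square of the main term in \eqref{phi} has integral $\frac1{2\pi x}+O(1/N)$ over the circle at depth $x$ below $w$, and on the cylinder this integral is $O(e^{-x/N}/N)$ for $x\ge N$. Replacing the sum in (d) by the integral costs $O(1+\sum|v-w|^{-3})=O(1)$. This proves (d).

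On the cylinder the sum in (e) vanishes row by row. In the plane we use the function
\[
u(v)=\frac{|v|^2-r^2}4-\pi r^2\Big(g(v)-\frac{\log r}{2\pi}\Big),
\]
which comes from the study of the divisible sandpile \cite{LP}. It satisfies $\lap u=1-\pi r^21_{\{0\}}$, and $u=O(1)$ where $|h(v)-r|\le1$. Since $\psi_w$ is harmonic on $S(r)$, Green's identity and (b) give $\sum_{S(r)}\psi_w=\pi r^2\kappa_w+O(1)$. Finally $\#S(r)=\pi r^2+O(N)$.
\end{proof}

Suppose that $T\in J$, that $r<h(w)$, and that both $r$ and $h(w)$ are within $\sqrt N$ of $t(T)$. Then $\kappa_w\sum_v(1_{A(T)}-1_{S(r)})=t(T)-r+O(1)$, so (e) gives
\begin{equation}\label{identity}
t(T)+M_w(T)=r+\sum_{A(T)\setminus S(r)}\psi_w-\sum_{S(r)\setminus A(T)}\psi_w+O(1).
\end{equation}
Thus $t+M_w$ measures the height of the cluster as seen from $w$.

Deviations of the martingales are controlled as follows. Let $\sigma\le\sigma'$ be stopping times. Suppose that $x_T$ is adapted, and that $|x_T|\le1/2$ and $\ee(x_T\mid\F_{T-1})\le0$ for $\sigma<T\le\sigma'$. Then $\prod(1+x_i)$ is a positive supermartingale. Since $\log(1+x)\ge x-x^2$,
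\begin{equation}\label{expo}
\pp\Big(\max_{\sigma\le T\le\sigma'}\sum_{\sigma<i\le T}(x_i-x_i^2)\ge u\ \Big|\ \F_\sigma\Big)\le e^{-u}.
\end{equation}

We also need Lemma A of \cite{JLS1}. We use it conditionally, so we include a proof, which follows theirs. Let $\square(v,m)$ be the set of sites within sup-distance $m$ of $v$.

\begin{lemma}[Thin tentacles]\label{tentacle}
There is an absolute constant $b_0>0$ with the following property. Let $v\in W$ and $2\le m\le\bar R$, and let $\sigma$ be a stopping time at which $\square(v,m)$ is empty. Then
\[
\pp\big(\#(A(\tau_v)\cap\square(v,m))\le b_0m^2\mid\F_\sigma\big)\le C_0e^{-c_0m^2/\log m}.
\]
\end{lemma}

\begin{proof}
Let $\epsilon$ be a small absolute constant and $b_0=\epsilon/256$. The square consists of $m+1$ concentric shells, and $A(\tau_v)$ meets each of them. Prescribe the number of its sites in each shell, with total at most $b_0m^2$. There are at most $m^{2m+2}$ ways to do so.

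Starting from the outside, group the shells into blocks. Block $j$ has the least number $\beta_j$ of shells for which its prescribed count $n_j$ is at most $\epsilon\beta_j^2$. Then $\beta_j\ge1/\epsilon$ and, by minimality, $n_j\ge\epsilon\beta_j^2/4$. At most $m/16$ shells are left over at the center. Let $p_j$ be the prescribed count in block $j$ and everything inside it, and let $I=\{j:p_{j+1}\ge p_j/2\}$. The $l$th block not in $I$ has $p_j\le2^{1-l}b_0m^2$, so these blocks have total width at most $7m/16$. Writing $I=\{j_1<j_2<\cdots\}$, we get $\sum\beta_{j_l}\ge m/2$. By Cauchy--Schwarz,
\[
p:=\sum_{j\in I}p_j\ge\frac\epsilon4\sum_l l\beta_{j_l}^2\ge\frac{c_0m^2}{\log m}.
\]

Run the process as long as no prescribed count is exceeded. Consider a walk that reaches the middle shell of block $j$, and follow it for $\lceil\sqrt\epsilon\beta_j^2\rceil$ more steps. With probability at least $1-C_0\sqrt\epsilon\ge15/16$ it stays in the block and ends at an empty site. Hence, given that a particle settles in block $j$ or farther in, the probability that it settles farther in is at most $1/16$. Reveal the position of each particle one block at a time. To realize the prescribed counts there must be $p$ such trials with $j\in I$, and at least half must succeed. This has probability at most $2^p16^{-p/2}=2^{-p}$. Summing over the prescriptions finishes the proof.
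\end{proof}

\section{Proof of Theorem \ref{clt}}

Fix a target $z$. From now on $R$ and $R'$ denote powers of two that are at least $R_0$, and $\langle x\rangle$ is the least such power that is at least $x$. For $R\le\bar R$ let $\sigma_R$ be the smaller of $\zeta$ and the first time the cluster meets $B(z,R)$. For $R>\bar R$ let $\sigma_R=0$. Put
\[
\sigma=\sigma_{R_0},\qquad M_{w,z}=M_w-M_z,\qquad Q(T)=2\pi\sum_{i\le T}\phi_z(v_i)^2.
\]
We take $R_0\ge6k$, so that $M_z$ is a martingale up to time $\sigma$. Note that $|v_T-z|\ge R-1$ for $T\le\sigma_R$. On $\Omega$, the times $\tau_z-1$, $\tau_z$ and $\sigma_R$ (for $R\le\bar R$) all belong to $J$.

For $R\le\bar R$ define
\[
\Gamma_R=\max_{0<|w-z|\le R/2}\ \max_{\sigma_{2R}\le T\le\sigma_R}
\Big(\frac R{|w-z|}\Big)^{1/2}|M_{w,z}(T)-M_{w,z}(\sigma_{2R})| .
\]
For an integer $K\ge0$ consider the following conditions. We assign a scale to each.
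\begin{enumerate}
\item For each $R\le\bar R$, we have $\Gamma_R\le K+R^{1/4}$. The scale is $2R$.
\item For each $w\in W$, with $R=\langle2|w-z|\rangle$, and for $\sigma_R\le T\le\sigma$,
\[
M_{w,z}(T)-M_{w,z}(\sigma_R)\ \begin{cases}\ge-K-R^{1/4}&\mbox{if }w\notin A(T),\\ \le K+R^{1/4}&\mbox{if }A(T)\cap B(w,3k)=\emptyset.\end{cases}
\]
The scale is $R$.
\item For each $v\in W$ and each integer $m\ge2$ with $K+|v-z|^{1/4}\le m\le\bar R$, we have $\#(A(\tau_v)\cap\square(v,m))>b_0m^2$. The scale is $\langle|v-z|+2m+2\rangle$.
\item We have $\kappa_z(\tau_z\wedge\zeta-\sigma)\le K+2\sum_{U\setminus A(\sigma)}\psi_z^+$. The scale is $R_0$.
\end{enumerate}
The \emph{defect} $K_z$ is the least $K$ for which all of the conditions hold.

\begin{lemma}\label{tests}
For $u\ge0$ and $R\le\bar R$, we have $\pp(\Gamma_R>u\mid\F_{\sigma_{2R}})\le Ce^{-\lambda u}$. For all $K$ and $R$,
\[
\pp(\mbox{some condition of scale $R$ fails}\mid\F_{\sigma_R})\le CR^Ce^{-\lambda K-R^{1/4}/2}.
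\]
In particular, $\pp(K_z>K)\le Ce^{-\lambda K}$.
\end{lemma}

\begin{proof}
Let $w\in B(z,R/2)$. Obtain $w_i$ by rounding the coordinates of $w-z$ toward zero to multiples of $2^i$. Then $w_0=w$, and $w_i=z$ once $2^i>|w-z|$. As $w$ varies there are at most $C_0(R/2^i)^2$ pairs $(w_i,w_{i+1})$. For each pair apply \eqref{expo} on $[\sigma_{2R},\sigma_R]$ with
\[
x_T=\pm4\lambda(R/2^i)(\phi_{w_i}-\phi_{w_{i+1}})(v_T).
\]
Lemma \ref{kernel}(c) gives $|x_T|\le CR|v_T-z|^{-2}$, with $C$ independent of $R_0$. Thus $\sum x_T^2\le C$, and $|x_T|\le1/2$ if $R_0$ is large. The probability that $M_{w_i}-M_{w_{i+1}}$ moves by more than $\frac u4(2^i/R)^{1/2}$ is therefore at most $C\exp(-\lambda u(R/2^i)^{1/2})$. For $u\ge1$ the sum over all pairs and all $i$ is at most $Ce^{-\lambda u}$. If none of these events occurs, then $\Gamma_R\le u$. This proves the first claim and handles condition 1.

There are at most $CR^3$ conditions of scale $R$, so we may treat them one at a time. For condition 2, use \eqref{mart} and \eqref{expo} with $x_T=\mp\lambda(\phi_w-\phi_z)(v_T)$. Here $\sum x_T^2\le C\log R$ by Lemma \ref{kernel}(c). In condition 3 the square is empty at time $\sigma_R$, and $K+R^{1/4}\le3m+C$, so Lemma \ref{tentacle} applies. For condition 4, \eqref{mart} shows that
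\[
\prod_{\sigma<i\le T}e^{\lambda\kappa_z}(1-\lambda\psi_z^+(v_i))
\]
is a supermartingale up to time $\tau_z\wedge\zeta$. Since $1-x\ge e^{-2x}$ on $[0,1/2]$, it exceeds $e^{\lambda K}$ at that time if the condition fails.
\end{proof}

The next lemma is deterministic. Put
\[
H(T)=t(T)+M_z(T),\qquad \omega(v)=K_z+|v-z|^{1/4}.
\]

\begin{lemma}[Local flatness]\label{flat}
On $\Omega$, if $T\in J$ and $T\le\sigma$, then every site $v$ in the symmetric difference of $A(T)$ and $S(H(T))$ satisfies
\[
|h(v)-H(T)|\le C_0\omega(v)+C.
\]
\end{lemma}

\begin{proof}
We drop $T$ from the notation. Since $z\notin A$, we can apply Lemma \ref{kernel}(e) to $z$ with $r=t-\Lambda$. Together with (b) this gives $M_z=O(\log N)$. So every height that occurs below is $t+O(\log N)$, and \eqref{identity} is available.

For $w\in W$ and $R=\langle2|w-z|\rangle$ we have
\[
\sum_{R'\ge R}(|w-z|/R')^{1/2}(K_z+R'^{1/4})\le C_0(K_z+R^{1/4}).
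\]
Conditions 1 and 2 therefore give
\begin{equation}\label{noise}
M_{w,z}\ \begin{cases}\ge-C_0\omega(w)-C&\mbox{if }w\notin A,\\ \le C_0\omega(w)+C&\mbox{if }A\cap B(w,3k)=\emptyset.\end{cases}
\end{equation}

First let $w\in S(H)\setminus A$, and take $r=h(w)-1$ in \eqref{identity}. By Lemma \ref{kernel}(a), each site with $|h(v)-h(w)|>C$ makes a negative contribution to the right side. The other sites contribute $O(1)$ by (b). Hence $H+M_{w,z}\le h(w)+C$, and \eqref{noise} gives
\begin{equation}\label{holes}
h(w)\ge H-C_0\omega(w)-C.
\end{equation}

For the sites above level $H$ we use a maximum principle. Let $\beta\ge2$ be an absolute constant to be chosen, and let $v^*$ maximize $h(v)-\beta|v-z|^{1/4}$ over $A$. Put $\ell=h(v^*)-H$ and $\omega^*=\omega(v^*)$. It suffices to prove $\ell\le\beta\omega^*+C$. We may therefore assume that $\ell\ge2\omega^*+2$ and that $\ell$ exceeds a large constant $C$.

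Let $w$ be a site nearest to the point at distance $2\ell$ directly above $v^*$. By maximality, every $v\in A$ satisfies
\begin{equation}\label{envelope}
h(v)\le h(v^*)+\beta|v-v^*|^{1/4}\le h(w)-\ell+\beta|v-w|^{1/4}.
\end{equation}
In particular $A\cap B(w,3k)=\emptyset$. Take $r=H$ in \eqref{identity} and use \eqref{noise}, to get
\begin{equation}\label{balance}
\sum_{A\setminus S(H)}\psi_w\le\sum_{S(H)\setminus A}\psi_w+C_0(\omega^*+\ell^{1/4})+C.
\end{equation}

The square $\square(v^*,\lfloor\ell/2\rfloor)$ lies above level $H$. By condition 3 it contains at least $c_0\ell^2$ sites of $A$, and $\psi_w\ge c_0/\ell$ on it. Any site of $A$ at which $\psi_w<0$ has $-C\le h(v)-h(w)\le\beta|v-w|^{1/4}$, by Lemma \ref{kernel}(a) and \eqref{envelope}. By (b), the left side of \eqref{balance} is thus at least $c_0\ell-C$.

A site $v\in S(H)\setminus A$ has $|v-w|\ge|v^*-w|\ge\ell$. If $r\le|v-w|<2r$, then by \eqref{holes} its depth below $H$ is at most $C_0(\omega^*+r^{1/4})$; the additive constant is absorbed because $\ell$ is large. There are at most $C_0r(\omega^*+r^{1/4})$ such sites, and $\psi_w\le C_0(\ell+r^{1/4})/r^2$ at each. Summing over $r=\ell,2\ell,4\ell,\dots$ bounds the sum on the right of \eqref{balance} by $C_0(\omega^*+\ell^{1/4})$.

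We have shown that $c_0\ell\le C_0(\omega^*+\ell^{1/4})+C$, with $c_0$ and $C_0$ independent of $\beta$. Choose $\beta\ge2C_0/c_0$.
\end{proof}

\begin{lemma}\label{approx}
On $\Omega$ we have
\begin{equation}\label{late}
|L(z)+M_z(\sigma)|\le C_0K_z+C.
\end{equation}
Moreover, for $R\le\bar R$,
\begin{gather}
Q(\sigma_R)=\log(N/R)+O(\log(K_z+2)),\label{clock}\\
|h(v_T)-h(z)|\le C(R+K_z+|v_T-z|^{1/4})\quad\mbox{for }\sigma_R<T\le\sigma.\label{horn}
\end{gather}
\end{lemma}

\begin{proof}
At time $\sigma_R$ some site of $B(z,R)$ is occupied, while a site nearest to the point at distance $R-3$ directly below $z$ is empty. Lemma \ref{flat} then gives
\begin{equation}\label{level}
|H(\sigma_R)-h(z)+R|\le C_0(K_z+R^{1/4})+C.
\end{equation}
Applying Lemma \ref{flat} again at times $\sigma_R$ and $\sigma$ gives \eqref{horn}. It also shows that sites in the symmetric difference of $A(\sigma_R)$ and $S(h(z)-R)$ satisfy $|h(v)-h(z)+R|\le C\omega(v)$. Those at distance between $r$ and $2r$ from $z$ contribute at most $C\min(1,(K_z+r^{1/4})/r)$ to $\sum\phi_z^2$. Summing over dyadic $r$ and using Lemma \ref{kernel}(d), we obtain \eqref{clock}.

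Finally,
\[
L(z)+M_z(\sigma)=\big(t(\tau_z)-t(\sigma)\big)+\big(H(\sigma)-h(z)\big).
\]
The second term is controlled by \eqref{level}. The first lies between $0$ and $2\kappa_z(\tau_z-\sigma)$. A site of $U\setminus A(\sigma)$ with $\psi_z>0$ lies in $W$ and satisfies $|h(v)-h(z)|\le C_0\omega(v)+C$. So the sum in condition 4 is at most $C_0K_z+C$, by Lemma \ref{kernel}(b). This proves \eqref{late}.
\end{proof}

We can now prove Theorem \ref{clt}. Regard each $z_i$ as a target, with $t_*=h(z_i)$, and let $M_i$ be $M_{z_i}$ stopped at its time $\sigma$. By \eqref{late} and Lemma \ref{tests}, we may replace $L(z_i)$ by the final value of $-M_i$. We claim that
\begin{equation}\label{bracket}
2\pi[M_i,M_j]-\log\frac N{1+|z_i-z_j|}\quad\mbox{is tight},
\end{equation}
where $[M_i,M_j]$ is the sum of the products of the increments.

Let $R=2\langle2|z_i-z_j|\rangle$. If $R>\bar R$, both terms are $O(1)$ by Lemma \ref{kernel}(c). Otherwise use the stopping times of $z_i$. Up to time $\sigma_R$, replacing $\phi_{z_j}$ by $\phi_{z_i}$ changes the bracket by $O(1)$, and \eqref{clock} applies. After that time, the sites in $B(z_i,R)$ contribute $O(1)$ by Lemma \ref{kernel}(c). The others contribute $O(\log(K_{z_i}+2))$ by \eqref{horn} and \eqref{count}. This proves \eqref{bracket}.

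If the increments of a sequence of martingales are bounded by constants tending to zero, and the sums of their squares tend in probability to a constant, then the final values are asymptotically normal with that variance \cite[Theorem 3.2]{HH}. Applying this to linear combinations of the $M_i/\sqrt{\log N}$ concludes the proof of Theorem \ref{clt}.

\section{Proof of Theorems \ref{fixed} and \ref{range}}

If $D=1$, let $\cZ$ be a ring consisting of targets. If $D=2$, let $\cZ$ be the set of all targets. In both cases $\#\cZ\asymp N^D$. Put
\[
\theta=2\sqrt{\pi D},\qquad n=D\log N,\qquad\mbox{so that}\quad \theta m_D=2n-\tfrac32\log n+O(1).
\]
We will prove, for either sign, that
\begin{align}
\pp\big(\Omega\cap\{\max_{\cZ}\pm L\ge m_D+y\}\big)&\le C(1+y)e^{-\theta y}&&(y\ge0),\label{upper}\\
\pp\big(\max_{\cZ}\pm L\le m_D-y\big)&\le Ce^{-cy}&&(0\le y\le\log N).\label{lower}
\end{align}

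Let us first deduce the theorems. We may assume $y\ge1$. For Theorem \ref{fixed} take $t_*=t=t(T)$, and call $\{r\le h<r+1\}$ the ring at $r$. If $\delta^+\ge m_1+y$, then the cluster, being connected, meets the ring at $t+m_1+y$, and it does so at a site with $-L\ge m_1+y$. If $\delta^-\ge m_1+y$ and $\Omega$ holds, then for some integer $0\le i\le\Lambda+1$ the ring at $t-m_1-y-i$ has an empty site, and there $L>m_1+y+i-1$. The upper tails follow from \eqref{upper}, summed over $i$. Conversely, a site with $\mp L>m_1-y+1$ in the ring at $t\pm(m_1-y)-\frac12\pm\frac12$ forces $\delta^\pm\ge m_1-y$. So the lower tails follow from \eqref{lower}.

For Theorem \ref{range}, the site $z$ at which $\delta^\pm(T)$ is attained satisfies $\mp L(z)\ge\delta^\pm(T)$. Cover the range of times by finitely many intervals $|t(T)-t_*|\le\bar R/2$ and apply \eqref{upper}. Conversely, $\delta^+(\tau_z)\ge-L(z)$ and $\delta^-(\tau_z-1)\ge L(z)-1$. Apply \eqref{lower} with $t_*=(y_0+y_1)N/2$, and with $\eta$ so small that $J$ lies in the given range.

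\subsection*{Change of measure}

Fix a sign and a target $z$, and put
\[
\xi_T=\mp\theta\,\phi_z(v_T)1_{\{T\le\sigma\}}.
\]
By \eqref{late}, $\sum\xi_T$ approximates $\pm\theta L(z)$. Also $\frac12\sum_{i\le T}\xi_i^2=DQ(T)$ for $T\le\sigma$. By Lemma \ref{kernel}(c), if $R_0$ is large, then
\begin{equation}\label{cubes}
|\xi_T|\le\frac1{12},\qquad \sum_{T\le\sigma_R}|\xi_T|^3\le\frac CR .
\end{equation}
This is our last requirement on $R_0$. A \emph{tilt} is a martingale $\cE_T=\prod_{i\le T}(1+c_i\xi_i)$ with predictable coefficients $|c_i|\le3$. It defines a probability measure $\tilde\pp=\cE_\sigma\pp$. The next lemma says that the defect stays of order one under every tilt. For $R\le\bar R$ let
\[
Y_R=K_z+\sum_{R\le R'\le\bar R}(R/R')^{1/2}\Gamma_{R'}.
\]

\begin{lemma}\label{tilt}
For every tilt and every $R\le\bar R$, we have $\tilde\ee(e^{\lambda Y_R/20};\Omega)\le C$.
\end{lemma}

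\begin{proof}
Let $\rho\le\rho'\le\sigma$ be stopping times. Let $E$ be an event on which $Q(\rho')-Q(\rho)\le q$, and suppose $\pp(E\mid\F_\rho)\le p$. For $|x|\le1/4$ we have $(1+x)^2\le(1+2x)e^{2x^2}$, and $\prod(1+2c_i\xi_i)$ is a martingale. Conditional Cauchy--Schwarz therefore gives
\begin{equation}\label{holder}
\ee(\cE_{\rho'};E)\le e^{C_0q}p^{1/2}.
\end{equation}

On $\Omega\cap\{K_z=K+1\}$, a condition of some scale $R$ fails for $K$, and \eqref{clock} gives $Q(\sigma)-Q(\sigma_R)\le C\log(R+K)$. Apply \eqref{holder} with $\rho=\sigma_R$ and $\rho'=\sigma$, use Lemma \ref{tests}, and sum over $R$ and $K$. This yields
\[
\tilde\pp(\Omega\cap\{K_z>u\})\le Ce^{-\lambda u/3}.
\]
On $\Omega\cap\{K_z\le u\}$ we have $Q(\sigma_R)-Q(\sigma_{2R})\le C\log(u+2)$. The event that this inequality holds and $\Gamma_R>u$ belongs to $\F_{\sigma_R}$. Applying \eqref{holder} to it, with $\rho=\sigma_{2R}$ and $\rho'=\sigma_R$, we get $\tilde\pp(\Omega\cap\{\Gamma_R>u\})\le Ce^{-\lambda u/3}$. The weights in $Y_R$ add up to less than $5$, so Jensen's inequality completes the proof.
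\end{proof}

\subsection*{A ballot estimate}

As in \cite{HNRR}, we obtain the exponent $3/2$ from the heat equation on a half-line. Let $p_0(x)=(1+|x|^2)^{-2}$ on $\R^3$ and let $p(\cdot,r)=e^{r\Delta}p_0$. Then
\[
f(d,r)=d\,p((d,0,0),r)
\]
solves $f_r=f_{dd}$. Every derivative of $p_0$ is $O(p_0)$, so every derivative of $p$ is $O(p)$, and every derivative of $f$ is $O(f)$ on $d\ge1$. Furthermore,
\begin{equation}\label{heat}
(1+|x|^2+6r)^{-2}\le p\le C_0(1+r)^{-3/2},\qquad|\nabla p|\le C_0(1+r)^{-1/4}p.
\end{equation}
The first inequality is Jensen's, and the second holds because $p_0$ is bounded and integrable. For the third, let $r\ge1$ and write $\nabla p=\ee(\frac B{2r}p_0(x+B))$, where $B$ is gaussian with covariance $2rI$. The event $|B|\le r^{3/4}$ contributes at most $r^{-1/4}p$. Since $p_0(x+B)\le4(1+|B|^2)^2p_0(x)$, its complement contributes at most $C_0r^{-3}p_0(x)\le C_0r^{-1}p$.

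Fix a deterministic time $T_0$ and numbers $y\ge0$ and $\gamma\in[3/4,1]$. Let $b$ be either zero or the function
\begin{equation}\label{barrier}
b(s)=\frac32\log\frac{n+1}{n+1-s\wedge n}.
\end{equation}
For $T\ge T_0$ define
\[
X_T=\sum_{T_0<i\le T}\xi_i,\qquad s_T=\frac12\sum_{T_0<i\le T}\xi_i^2,\qquad d_T=y+2\gamma s_T-b(s_T)-X_T .
\]
Thus $d_T$ is the distance from $X_T$ to a barrier. Its steps are smaller than $1/2$. For integers $j,u\ge0$ let $E(j,u)$ be the event that, for some $T\ge T_0$,
\[
d_i\ge0\ \mbox{ for }T_0\le i\le T,\qquad d_T\le u,\qquad\lfloor s_T\rfloor=j.
\]

\begin{lemma}\label{ballot}
(a) Let $\nu\ge1$, and let $\rho\ge T_0$ be a stopping time such that $d_T\ge0$ and $s_T\le\nu-1$ for $T_0\le T<\rho$. There is a tilt, with $c_T=0$ outside $(T_0,\rho]$, such that for $T_0\le T\le\rho$,
\[
F_T:=e^{\gamma X_T-\gamma^2s_T}f(d_T+2,\nu-s_T)\le C(y+2)\nu^{-3/2}\cE_T .
\]
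(b) For all $j$, $u$ and $R\le\bar R$,
\[
\ee\big(e^{\lambda Y_R/20};E(j,u)\cap\Omega\big)\le\frac{C(y+2)(u+2)^4}{(j+1)^{3/2}}\,e^{-\gamma^2j+\gamma(b(j)+u-y)} .
\]
\end{lemma}

\begin{proof}
We make each step in two stages. First keep the value of $b$ fixed. Then $F$, as a function of $(X,s)$, solves $F_s+F_{XX}=0$. By Taylor's formula,
\[
F(X+\xi,s+\xi^2/2)=F(X,s)\,(1+c\xi+O(|\xi|^3)),\qquad c=F_X/F.
\]
We have $|c|\le3$, because $|\nabla p_0|\le2p_0$. These coefficients define the tilt, and by \eqref{cubes} the cubic errors cost a bounded factor. Next update $b$. By \eqref{heat}, this increases $\log F$ by at most $C(1+\nu-s_T)^{-1/4}(b(s_T)-b(s_{T-1}))$. The sum of these increases is at most
\[
C\int_0^{\nu\wedge n}(1+\nu-s)^{-1/4}(1+n-s)^{-1}ds\le C.
\]
Since $F_{T_0}\le C(y+2)\nu^{-3/2}$, we have proved (a).

For (b) take $\nu=j+2$. Let $\rho$ be the first time $T\ge T_0$ at which $E(j,u)$ is realized, or $d_T<0$, or $s_T\ge j+1$, or $T\ge\sigma$. Note that
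\begin{equation}\label{exponent}
\gamma X_T-\gamma^2s_T=\gamma^2s_T+\gamma(y-b(s_T)-d_T).
\end{equation}
On $E(j,u)$ we therefore have $F_\rho\ge c(u+2)^{-4}e^{\gamma^2j+\gamma(y-b(j)-u)}$. Now combine (a) with Lemma \ref{tilt}.
\end{proof}

\subsection*{The upper bound}

We prove \eqref{upper}, with $y/\theta$ in place of $y$. Take $T_0=0$, $\gamma=1$ and $b$ as in \eqref{barrier}. Superscripts will indicate the target. For $R\le\bar R$ put $j_R=D\log(N/R)$. Choose $\cZ_R\subset\cZ$, with $\#\cZ_R\le Ce^{j_R}$, so that every point of $\cZ$ is within $R/2$ of $\cZ_R$. Take $\cZ_{R_0}=\cZ$.

Suppose that $\Omega$ holds and that $\pm\theta L(z')\ge\theta m_D+y$ for some $z'\in\cZ$. We claim that there are $R\le\bar R$, $z\in\cZ_R$ and $T$ such that, with $u=\lceil C_0Y_R^z+C\rceil$,
\begin{equation}\label{witness}
d^z_i\ge-u\ \mbox{ for }i\le T,\qquad d^z_T\le u,\qquad|s^z_T-j_R|\le u.
\end{equation}

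If $d^{z'}$ never becomes negative, take $z=z'$, $R=R_0$ and $T=\sigma^z$. Then \eqref{witness} follows from \eqref{late} and \eqref{clock}.

Otherwise let $T\le\sigma^{z'}$ be the first time that $d^{z'}_T<0$, and let $\ell$ be the distance from $z'$ to $A(T)$. If $\ell\le4R_0$, take $z=z'$ and $R=R_0$, and use \eqref{clock}. If not, let $R$ be the largest power of two not exceeding $\min(\ell/2,\bar R)$, and choose $z\in\cZ_R$ within $R/2$ of $z'$. Then $\sigma^z_{8R}\le T\le\sigma^z_R$, so \eqref{clock} gives the last inequality of \eqref{witness}. Up to time $T$ we have $|X^z-X^{z'}|\le\theta Y^z_R$ by the definition of $\Gamma$, and $|s^z-s^{z'}|\le C$ by Lemma \ref{kernel}(c). These give the other two inequalities.

In each case we have used $C\log(K_z+2)\le K_z+C'$. Thus the constant $C_0$ in the definition of $u$ does not depend on $\lambda$, and we now fix $\lambda=140C_0$.

The conditions \eqref{witness} imply $E(j,2u)$, with $y+u$ in place of $y$, for some $j$ with $|j-j_R|\le u+1$. By the choice of $\lambda$, we also have $e^{\lambda Y^z_R/20}\ge ce^{7u}$. Replacing $j$ by $j_R$ in Lemma \ref{ballot}(b) costs a factor of at most $Ce^{4u}$. So for given $R$, $z$ and $u$ the probability is at most
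\[
C(1+y)e^{-y}e^{-u}(j_R+1)^{-3/2}e^{b(j_R)-j_R}.
\]
Summing over $u$, $z$ and $R$ gives
\[
C(1+y)e^{-y}\sum_R\Big(\frac{n+1}{(j_R+1)(n+1-j_R)}\Big)^{3/2}\le C(1+y)e^{-y}.
\]
This proves \eqref{upper}.

\subsection*{The lower bound}

Let $a\le n/10$ exceed a large constant $C$. Call $z\in\cZ$ \emph{good} if
\[
K_z\le a\qquad\mbox{and}\qquad\sum_T\xi_T\ge2n-\tfrac32\log n-17a.
\]
On $\Omega$, a good site has $\pm L(z)>m_D-C_0a$ by \eqref{late}. So \eqref{lower} will follow once we show that
\begin{equation}\label{nogood}
\pp(\Omega\cap\{\mbox{no site is good}\})\le Ce^{-a/4}.
\end{equation}
We attach to each site a weight that is nearly a martingale and that ends up concentrated on the event that the site is good. The total weight is a relative of the derivative martingale of \cite{LaS}, and we show that it hardly moves.

Choose powers of two $R_1\asymp e^{a/D}$ and $R_2\asymp Ne^{-a/D}$. For each $z$ choose $T_0$ with $|t(T_0)-h(z)+R_2|\le1$. On $\Omega$ we have $\sigma_{2R_2}\le T_0\le\sigma_{R_2/2}$, and so
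\begin{equation}\label{start}
DQ(T_0)=a+O(\log(K_z+2)).
\end{equation}
Take $y=1$, $b=0$, $\nu=n-3a$ and $\gamma^2=1-\frac{3\log\nu}{2\nu}$. Then
\begin{equation}\label{gamma}
2\gamma\nu\ge2\nu-\tfrac32\log\nu-1,\qquad e^{(\gamma^2-1)j}\le\Big(\frac{\nu-j+1}\nu\Big)^{3/2}\quad(0\le j\le\nu).
\end{equation}
The second inequality holds because $\nu^x\le1+x\nu$ on $[0,1]$.

Put $j^*=\min(j+1,\nu-j+1)$. Let $u_j=(j^*)^{1/24}$ if $j^*\ge e^a$, and $u_j=0$ otherwise. Let $\rho$ be the first time $T\ge T_0$ at which
\[
d_T\le u_{\lfloor s_T\rfloor},\qquad\mbox{or}\quad s_T>\nu-1,\qquad\mbox{or}\quad T\ge\sigma_{R_1}.
\]
Let $F$ and $\cE$ be given by Lemma \ref{ballot}(a). If $T\le\rho$, $d_T>0$, $\lfloor s_T\rfloor=j$ and $\lceil d_T\rceil=u$, then $E(j,u)$ occurs, and by \eqref{exponent},
\begin{equation}\label{Fsize}
F_T\le C(u+2)(\nu-j+1)^{-3/2}e^{\gamma^2j-\gamma u}.
\end{equation}

The weight of $z$ is
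\[
V_T=e^{\gamma X_T-\gamma^2s_T}f^\circ(d_T,\nu-s_T),\qquad f^\circ(d,r)=\frac{d\,e^{-d^2/(1+4r)}}{(1+4r)^{3/2}}.
\]
The function $f^\circ$ is built from $e^{-|x|^2}$ in the same way that $f$ is built from $p_0$. Hence it solves the heat equation, and for $d\ge-1$ it and its derivatives are $O(f(d+2,r))$. Taylor's formula gives
\[
V_\rho=f^\circ(1,\nu)+\sum_{T_0<T\le\rho}\alpha_T\xi_T+\mathrm{Err},\qquad|\mathrm{Err}|\le C\sum_{T_0<T\le\rho}F_{T-1}|\xi_T|^3,
\]
where $\alpha_T$ is predictable and $|\alpha_T|\le CF_{T-1}$. Let $\cM$ be the sum over $z\in\cZ$ of the middle terms, and let $Z=f^\circ(1,\nu)\#\cZ\asymp N^D\nu^{-3/2}$. We will prove that
\begin{align}
\ee|\mathrm{Err}|&\le Ce^{-a/4}\nu^{-3/2},\label{one}\\
\ee(V_\rho^+;\Omega\cap\{z\mbox{ is not good}\})&\le Ce^{-a/4}\nu^{-3/2},\label{two}\\
\ee|\cM|&\le Ce^{-a/4}Z.\label{three}
\end{align}
Since $Z\le\sum_zV_\rho^++|\cM|+\sum_z|\mathrm{Err}|$, Markov's inequality then gives \eqref{nogood}.

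\medskip\noindent\emph{Proof of \eqref{one}.}
We have $F_{T-1}\le C\nu^{-3/2}\cE_T$. By \eqref{cubes},
\[
\ee|\mathrm{Err}|\le C\nu^{-3/2}\,\tilde\ee\sum_{T\le\sigma_{R_1}}|\xi_T|^3\le C\nu^{-3/2}/R_1 .
\]

\medskip\noindent\emph{Proof of \eqref{two}.}
We may assume $d_\rho>0$, since otherwise $V_\rho\le0$. Then $V_\rho\le CF_\rho\le C\nu^{-3/2}\cE_\sigma$, so we may discard events of $\tilde\pp$-probability $O(e^{-a})$. By Lemma \ref{tilt}, we may assume $K_z\le a$. The tilt does not act before $T_0$ or after $\rho$, so by \eqref{expo} we may also assume
\begin{equation}\label{ends}
\sum_{T\le T_0}(\xi_T+\xi_T^2)\ge-a,\qquad\sum_{T>\rho}(\xi_T+\xi_T^2)\ge-a.
\end{equation}

By \eqref{Fsize} and Lemma \ref{ballot}(b), the event $0<d_\rho\le u_{\lfloor s_\rho\rfloor}$ contributes at most
\[
C\sum_{j:\,j^*\ge e^a}u_j^6\,(\nu j^*)^{-3/2}\le Ce^{-a/4}\nu^{-3/2}.
\]
Outside this event $s_\rho>\nu-1$, because \eqref{clock} and \eqref{start} give $s_{\sigma_{R_1}}=n-2a+O(\log a)>\nu$. If now $d_\rho>a$, then $V_\rho\le Ce^{-a}F_\rho$, since $f^\circ$ has gaussian decay in $d$ and $f$ has polynomial decay. This contribution is also acceptable.

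In the remaining case $z$ is good. Indeed, \eqref{gamma} gives
\[
X_\rho=1+2\gamma s_\rho-d_\rho\ge2n-\tfrac32\log n-7a-2.
\]
The sum of $\xi_T^2$ over $T\notin(T_0,\rho]$ is $2DQ(\sigma)-2s_\rho\le7a$. By \eqref{ends}, these times contribute at least $-9a$ to $\sum\xi_T$.

\medskip\noindent\emph{Proof of \eqref{three}.}
Write $\cM=\sum_j\cM_j$, where $\cM_j$ collects the pairs $(z,T)$ with $T_0<T\le\rho$ and $\lfloor s_{T-1}\rfloor=j$. Fix $j$. All sums over $T$ below are restricted to these pairs. Put $\ell=Ne^{-(a+j)/D}$, which is at least $R_0$, and
\[
\chi(z,v)=\frac1N+1_W(v)\Big(1+\frac{|h(v)-h(z)|}{\ell+|v-z|^{1/4}}\Big)^{-3}.
\]
We claim that for every $v\in U$,
\begin{equation}\label{schur}
\sum_{z\in\cZ}\chi(z,v)|\psi_z(v)|\le C\ell^{D-1}.
\end{equation}
The sum of $|\psi_z(v)|$ over a ring of targets $z$ is $O(1)$, by Lemma \ref{kernel}(a) if $v\in W$ and by (c) if not. This settles the case $D=1$, and also the term $1/N$ when $D=2$. For the other term, by Lemma \ref{kernel}(a) and \eqref{count}, the targets with $r\le1+|z-v|<2r$ contribute at most $C\min(r,(\ell+r^{1/4})^2/r)$. The sum over dyadic $r$ is $O(\ell)$, which proves the claim.

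An increment of $\cM_j$ has conditional mean zero, and it differs from $\mp\theta\sum_z\alpha^z_T\psi_z(v_T)$ by a predictable quantity. So Cauchy--Schwarz and \eqref{schur} give
\begin{equation}\label{L2}
\ee\cM_j^2\le C\ell^{D-1}\sum_{z\in\cZ}\ee\sum_T F_{T-1}^2\frac{|\psi_z(v_T)|}{\chi(z,v_T)} .
\end{equation}
Each term on the right involves only one target. Since $F_{T-1}\le CN^2$ and there are $O(N^2)$ values of $T$, the event $\Omega^c$ contributes $O(N^{-50})$.

On $\Omega$, \eqref{start} shows that the times in the sum satisfy
\[
Q(T-1)\ge\log(N/\ell)-C\log(K_z+2).
\]
They also satisfy $T>T_0\ge\sigma_{\bar R}$. By \eqref{clock}, they therefore exceed $\sigma_R$ for some $R\le\bar R$ with $R\le(K_z+2)^C\ell$. Then \eqref{horn} and Lemma \ref{kernel}(b) give
\[
\sum_T\frac{|\psi_z(v_T)|}{\chi(z,v_T)}\le C(K_z+2)^C\ell\le Ce^{\lambda K_z/20}\ell .
\]
We bound $F_{T-1}$ by \eqref{Fsize}, noting that $d_{T-1}>u_j$, and apply Lemma \ref{ballot}(b). The contribution of $\Omega$ to \eqref{L2} is at most
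\[
\frac{C\ell^DN^De^{\gamma^2j}}{(\nu-j+1)^3(j+1)^{3/2}}\sum_{u>u_j}(u+2)^6e^{-\gamma u}
\le CZ^2e^{-a}(j^*)^{-3/2}e^{-u_j/2}.
\]
In the last step we used $\ell^D=N^De^{-a-j}$ and \eqref{gamma}. Taking square roots and summing over $j$, we obtain
\[
\ee|\cM|\le CZe^{-a/2}\sum_j(j^*)^{-3/4}e^{-u_j/4}\le CZe^{-a/4}.
\]
This proves \eqref{three}, and completes the proof of Theorems \ref{fixed} and \ref{range}.

\section{Further remarks and questions}

In terms of the number $T$ of particles in the plane, Theorem \ref{fixed} says that the outradius of the cluster exceeds its inradius by
\[
\frac1{\sqrt\pi}\log T-\frac3{2\sqrt\pi}\log\log T
\]
plus a tight error. The leading constant is $0.564\ldots$, while the simulations of \cite{FL} suggested about $0.528$. The second term lowers the apparent slope at any finite size.

We have proved tightness, but not convergence in law. On the cylinder $t(T)+\delta^+(T)$ is an integer, so $\delta^+-m_1$ can converge only when $t(T)+m_1$ converges modulo one. In the plane, the gaussian theory \cite{DRZ} suggests a randomly shifted Gumbel limit. To prove this one would need a limit law for the error in \eqref{late} under the tilted measure, and we have only bounded that error.

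Corollary \ref{cor} identifies the almost sure upper limit of $\delta^\pm(T)/\log t(T)$. By Theorem \ref{fixed} the lower limit is at most $1/\sqrt\pi$. We expect equality, but our bound on the left tail is too weak to prove it.

In dimensions three and higher the maximum fluctuation is of order $\sqrt{\log r}$ (see \cite{AG2,AG3}), and the variance at a single site should be bounded. The error in \eqref{late} is then as large as the martingale itself, so the present method does not identify the constant.

\end{document}
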